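\documentclass[11pt, a4paper, oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{cond}[thm]{Condition}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Push}{Push}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title[Real loci of elliptic threefolds]{Every Closed 3-Manifold is the Real Locus of an Elliptic Threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

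\begin{abstract}
We show that every closed 3-manifold, orientable or not, is diffeomorphic to the real locus of a smooth projective minimal threefold of Kodaira dimension 2. This settles the problem, raised by Koll\'ar, of which 3-manifolds occur for real elliptic threefolds. For connected manifolds our threefolds are complete intersections in $\CP^2\times\CP^2\times\CP^2$, invariant under a non-standard antiholomorphic involution. The main step is to carry out Dehn surgery on one circle of a real fibre by changing the equations.
\end{abstract}

\maketitle

\section{Introduction}

A real structure on a smooth complex projective variety $X$ is an antiholomorphic involution, and the real locus $X(\bbR)$ is its set of fixed points. Nash \cite{Nash} and Tognoli \cite{Tognoli} showed that there is no general restriction on the topology of this set.

\begin{thm}[Nash, Tognoli]
\label{thm:NT}
Every closed smooth manifold is diffeomorphic to the real locus of a smooth real projective variety.
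\end{thm}

The proof uses polynomials of large degree and gives no control over the Kodaira dimension $\kappa(X)$. Nash asked whether a connected manifold always has a rational model. In dimension 3 the answer is yes if $X$ may be singular, by Benedetti and Marin \cite{BM}, or non-projective, by Koll\'ar \cite{KollarNP}. For smooth projective threefolds it is no. Koll\'ar \cite{KollarERA,KollarII} showed that the orientable real loci of uniruled threefolds are very special, and Viterbo and Eliashberg showed that no real component of a uniruled threefold is hyperbolic, see \cite{Kharlamov}. In the other direction, Huisman and Mangolte \cite{HM1,HM2} realised all orientable Seifert manifolds and all connected sums of lens spaces as real components of uniruled threefolds. A survey is given in \cite{Mangolte}.

Much less is known between the uniruled threefolds and those of general type. The published constructions that we know give special families of manifolds, such as the mapping tori with finite monodromy found in Calabi--Yau threefolds by Chiu, Platt and Spicer \cite{CPS}. In \cite[\S 2.4]{KollarII} Koll\'ar posed the problem of finding the topology of $X(\bbR)$ when $X$ is an \emph{elliptic threefold}, that is, when $X$ maps onto a surface with general fibre a curve of genus one. No section is required. He also suggested looking for a simple algebraic model of a given 3-manifold, and asked whether a hyperbolic real locus forces $X$ to be of general type \cite[Question 2.5]{KollarII}.

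In this paper we will prove that \emph{every closed $3$-manifold is diffeomorphic to the whole real locus of a smooth projective elliptic threefold with $\kappa=2$}. So there is no 3-manifold all of whose algebraic models are of general type. The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:all}.

Our setting resembles that of Clancy's search \cite{Clancy} for $\mathrm{Spin}(7)$-manifolds, which builds on a construction of Joyce \cite{Joyce}. One fixes a toric ambient space with a non-standard antiholomorphic involution, in which conjugation is combined with an involution of the lattice. One then varies the invariant equations inside a single complex family, and the fixed points, and so the resulting manifolds, change. We work in $\CP^2\times\CP^2\times\CP^2$ with the involution that exchanges the last two factors. A real fibre is then cut out of $\CP^2$ by three Hermitian forms. One such fibre consists of two circles which can be rotated independently, and this lets us perform Dehn surgery on either circle alone.

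The topological part of the argument follows Lickorish's proof \cite{Lick62} of the surgery theorem. For non-orientable manifolds we cut along a one-sided surface, in the spirit of Rubinstein \cite{Rubinstein}. Surgery on the fibres of a smooth map from a 3-manifold to a surface is familiar from Turaev's theory of shadows, see \cite{CT}. Our difficulty is that the fibres have to be real curves of genus one, so a smooth fibre has at most two circles.

\section{Review of Dehn twists}
\label{sec:twists}

We recall three standard results and deduce from them the generating set that we need. For a compact oriented surface $F$ let $\Mod(F)$ be the group of isotopy classes of orientation-preserving diffeomorphisms which fix $\partial F$ pointwise. We write $T_c$ for the Dehn twist about a simple closed curve $c$.

\begin{defn}
Let $c$ be a knot in a 3-manifold, with a solid torus neighbourhood and a chosen longitude. A \emph{unit surgery} on $c$ is a Dehn surgery in which the new meridian is the old meridian plus or minus the longitude.
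\end{defn}

The first result is from \cite{Lick62}.

\begin{prop}
\label{prop:twistsurgery}
Cutting $F\times[0,1]$ along $F\times\{t\}$ and regluing by $T_c^{\pm1}$ gives the same manifolds, relative to the boundary, as the two unit surgeries on $c\times\{t\}$. Here the longitude is a parallel copy of $c$ in $F\times\{t\}$.
\end{prop}

\begin{defn}
\label{def:Fm}
Let $m\geq3$. On a sphere with poles $x_0,x_1$ choose circles of latitude $\lambda_0,\dotsc,\lambda_m$, numbered from $x_0$ to $x_1$, and a closed disc $B_i$ between $\lambda_{i-1}$ and $\lambda_i$ for $1\leq i\leq m$. Let $P$ be the complement of the interiors of the discs. Choose $m-1$ disjoint arcs in $P$, of which the $i$th joins $B_i$ to $B_{i+1}$, crosses $\lambda_i$ once and misses the other $\lambda_j$.

Let $\overline F=P^+\cup P^-$ be the double of $P$, a closed surface of genus $m-1$. The \emph{standard curves} are the circles $\mu_i=\partial B_i$, the doubles $\delta_i$ of the arcs, and the copies $\lambda_i^\pm\subset P^\pm$ of the $\lambda_i$. We define $F_m$ to be $\overline F$ with small open discs about the two poles of $P^+$ removed.
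\end{defn}

The curves $\mu_1,\delta_1,\mu_2,\dotsc,\delta_{m-1},\mu_m$ form a \emph{chain}: consecutive curves cross once, and the others are disjoint. The complement of the chain in $\overline F$ consists of two open discs, one in each of $P^\pm$. The chain and the curves $\lambda_2^-,\dotsc,\lambda_{m-2}^-$ are the $3(m-1)-1$ curves of Lickorish \cite{Lick64}, \cite[Th. 4.13]{FM}, so his theorem takes the following form.

\begin{thm}[Lickorish]
\label{thm:lickorish}
The twists about the $\mu_i$, $\delta_i$ and $\lambda_i^-$ generate $\Mod(\overline F)$.
\end{thm}

The third result can be found in \cite[Prop. 3.19 and \S 4.2]{FM}.

\begin{thm}[Birman]
\label{thm:birman}
Let $G$ be a compact connected oriented surface with $\chi(G)<0$, let $x$ be an interior point, and let $G^\circ$ be the complement of an open disc about $x$. The quotient of $\Mod(G^\circ)$ by the twist about the new boundary circle is the group $\Mod(G,x)$ of mapping classes fixing $x$, and there is an exact sequence
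\[
1\longrightarrow\pi_1(G,x)\xrightarrow{\ \Push\ }\Mod(G,x)\longrightarrow\Mod(G)\longrightarrow1.
\]
We have $\phi\Push(\gamma)\phi^{-1}=\Push(\phi_*\gamma)$. If $\gamma$ is the core of an embedded annulus with boundary $c\cup c'$, then $\Push(\gamma)=(T_cT_{c'}^{-1})^{\pm1}$.
\end{thm}

\begin{prop}
\label{prop:generate}
The twists about the standard curves generate $\Mod(F_m)$.
\end{prop}

\begin{proof}
Let $H$ be the subgroup that they generate, and let $F'$ be $F_m$ with the disc about $x_0$ filled in. By Theorem \ref{thm:lickorish}, $H$ maps onto $\Mod(\overline F)$. We apply Theorem \ref{thm:birman} first to $(G,x)=(\overline F,x_1)$, where $G^\circ=F'$, and then to $(G,x)=(F',x_0)$, where $G^\circ=F_m$. The boundary twists lie in $H$, since they are the twists about $\lambda_m^+$ and $\lambda_0^+$. So in both cases it is enough to show that
\[
K=\{\gamma\in\pi_1(G,x):\Push(\gamma)\text{ lies in the image of }H\}
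\]
is all of $\pi_1(G,x)$. Note that $K$ is a subgroup and is invariant under $H$.

Orient the curves of the chain and number them $c_1,\dotsc,c_{2m-1}$, starting from $\mu_m$ in the first case and from $\mu_1$ in the second. Then $c_1$ bounds an annulus containing $x$, whose other boundary circle is $\lambda_{m-1}^+$ or $\lambda_1^+$ respectively. Let $w_1$ be an arc in this annulus from $x$ to $c_1$ which misses $c_2$. Let $w_{j+1}$ be $w_j$ followed by the positively directed arc of $c_j$ which ends at $c_j\cap c_{j+1}$. Put $\gamma_j=w_jc_jw_j^{-1}$.

The loops $\gamma_j$ generate $\pi_1(G,x)$, because $G$ is obtained from a neighbourhood of the chain by attaching either two discs, or one disc and a collar. The loop $\gamma_1$ is homotopic to the core of the annulus, so $\gamma_1\in K$. The curve $c_{j+1}$ misses $w_j$ and crosses $c_j$ once, so
\[
(T_{c_{j+1}})_*\gamma_j=\gamma_{j+1}^{\pm1}\gamma_j.
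\]
By induction every $\gamma_j$ lies in $K$.
\end{proof}

\section{Antiholomorphic involutions and complete intersections}

Consider the antiholomorphic involution of $\CP^2\times\CP^2\times\CP^2$ given by
\begin{equation}
\label{eq:tau}
\tau:(b,v,v')\longmapsto(\overline b,\overline{v'},\overline v).
\end{equation}
Its fixed set is $\RP^2\times\CP^2$. A real equation which is bilinear in $v$ and $v'$ restricts there to a Hermitian form in $v$. This leads to the following definition.

\begin{defn}
A \emph{net} is a triple $h=(h_1,h_2,h_3)$ of Hermitian forms on $\bbC^3$. We write $\cN$ for the real vector space of nets, and $Z(h)$ for the zero set of the map $\CP^2\rightarrow\bbR^3$ given by $[v]\mapsto h(v)/|v|^2$. We say $h$ is \emph{regular} if $0$ is a regular value of this map.
\end{defn}

The regular nets form an open set, and the zero set of a regular net is a union of circles. Our 3-manifolds will come from families of nets satisfying the following condition.

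\begin{cond}
\label{cond:Phi}
The map $\Phi:\RP^2\rightarrow\cN$ is smooth, and $0$ is a regular value of the map
\[
\RP^2\times\CP^2\longrightarrow\bbR^3,\qquad(b,[v])\longmapsto\Phi(b)(v)/|v|^2.
\]
\end{cond}

The zero set $Z(\Phi)$ is then a closed 3-manifold. It maps to $\RP^2$ with fibres $Z(\Phi(b))$, which need not all be regular. We make it algebraic by the usual approximation argument. The degree grows only in the direction of the base, and this keeps the Kodaira dimension below 3.

\begin{prop}
\label{prop:algebraic}
Suppose $\Phi$ satisfies Condition \ref{cond:Phi}. For every sufficiently large $d$ there is a smooth $\tau$-invariant complete intersection $X$ of three hypersurfaces of degree $(2d,1,1)$ such that
\begin{itemize}
\item[(i)] $X(\bbR)$ is diffeomorphic to $Z(\Phi)$;
\item[(ii)] the first projection $\pi:X\rightarrow\CP^2$ is flat, and its general fibre is a smooth connected curve of genus one;
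\item[(iii)] $X$ is simply-connected and $K_X=\pi^*\mathcal O(6d-3)$, so $X$ is minimal and $\kappa(X)=2$.
\end{itemize}
\end{prop}

\begin{proof}
Lift $\Phi$ to an even map on the unit sphere in $\bbR^3$. Approximate it in the $C^1$ norm by a polynomial map and take the even part. Multiplying the homogeneous terms by powers of $b_0^2+b_1^2+b_2^2$ makes this polynomial homogeneous of any large even degree $2d$, without changing it on the sphere. Every map which is $C^1$-close enough to $\Phi$ satisfies Condition \ref{cond:Phi} and has zero set diffeomorphic to $Z(\Phi)$.

Write the components of the approximation as $\sum p^l_{ij}(b)v_i\overline v_j$ for $l=1,2,3$, where the coefficients of $p^l_{ji}$ are the conjugates of those of $p^l_{ij}$. The polynomials
\[
E_l(b,v,v')=\sum_{i,j}p^l_{ij}(b)v_iv'_j
\]
have degree $(2d,1,1)$ and satisfy $E_l\circ\tau=\overline{E_l}$. The triples with this symmetry are a real form of the complex vector space of all triples of this degree, so any non-empty open set of them is Zariski dense. After a small perturbation we may therefore assume that $(E_1,E_2,E_3)$ lies in any given non-empty Zariski open set. By Bertini's theorem $X=\{E_1=E_2=E_3=0\}$ is then a smooth threefold, and (i) holds.

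Containing a given subvariety of dimension at least 2 of $\CP^2\times\CP^2$ imposes at least 3 linear conditions on a bilinear form, since the subvariety spans at least a plane in the Segre embedding. Choosing the forms one at a time, we see that the triples of bilinear forms whose zero set is not a curve have codimension at least 3. Evaluation at each $b\in\CP^2$ is surjective and $b$ varies in dimension 2, so a general $(E_1,E_2,E_3)$ avoids these triples for all $b$. Hence $\pi$ is equidimensional, and so flat. Its general fibre is a smooth intersection of three divisors of degree $(1,1)$, which is connected and has trivial canonical bundle. This proves (ii). Part (iii) follows from the Lefschetz hyperplane theorem and adjunction.
\end{proof}

It remains to show that every closed connected 3-manifold has the form $Z(\Phi)$.

\section{Surgery on the fibres}

\subsection{Split nets}
Let $v=(z,u,e)$ be coordinates on $\bbC^3$. We will use the nets
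\begin{equation}
\label{eq:net}
\begin{split}
h_1&=|z|^2-\alpha|e|^2-\beta\re(u\overline e),\\
h_2&=2\im(u\overline e),\\
h_3&=|u|^2-2\re(az\overline u)-\re(pz\overline e)-q|e|^2,
\end{split}
\end{equation}
where $\alpha,\beta,q\in\bbR$ and $a,p\in\bbC$. If $e=0$ then $h_1=h_3=0$ forces $z=u=0$. So we may put $e=1$, and then $h_2=0$ says that $u$ is real. In terms of $w=u-\re(az)$ the other two equations are
\begin{equation}
\label{eq:affine}
|z|^2=\alpha+\beta u,\qquad w^2=\re(az)^2+\re(pz)+q.
\end{equation}

\begin{exmp}
\label{ex:sheets}
Suppose $a=p=0$ and $q=1$, and put $\rho_\pm=\alpha\pm\beta$. The zero set consists of an \emph{upper sheet} $\{w=1,\ |z|^2=\rho_+\}$ and a \emph{lower sheet} $\{w=-1,\ |z|^2=\rho_-\}$. Each is a circle, a point or empty.
\end{exmp}

\begin{exmp}
\label{ex:double}
Suppose $\alpha=1$ and $\beta=0$, so that $z=\exp(i\theta)$. The zero set is $\{w^2=f(\theta)\}$, where
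\begin{equation}
\label{eq:f}
f=\re(az)^2+\re(pz)+q
\end{equation}
is a trigonometric polynomial of degree at most 2. The net is regular if and only if all real zeros of $f$ are simple.
\end{exmp}

Let $h^0$ be the net
\[
h^0=\bigl(|z|^2-\tfrac12(|u|^2+|e|^2),\ 2\im(u\overline e),\ |u|^2-|e|^2\bigr).
\]
It is regular, and its zero set consists of the two circles $C_\pm=\{u=\pm e,\ |z|=|e|\}$.

\begin{defn}
A net is \emph{split} if it can be joined to $h^0$ by a path of regular nets.
\end{defn}

\begin{lem}
\label{lem:split}
The net of Example \ref{ex:double} is split if either
\begin{itemize}
\item[(i)] $a=p=0$ and $q=1$, or
\item[(ii)] $f$ has four simple zeros on the circle.
\end{itemize}
\end{lem}

\begin{proof}
The group $\GL(3,\bbC)\times\GL^+(3,\bbR)$ acts on $\cN$ by changing coordinates and recombining the forms. It is connected and preserves regularity, so it preserves the set of split nets. In case (i) we have $h^0=(h_1-\frac12h_3,h_2,h_3)$, so the net is split.

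In case (ii), $f$ is a non-zero multiple of $\prod_{j=1}^4\sin\frac12(\theta-\vartheta_j)$, where the $\vartheta_j$ are its zeros. By moving the zeros and rescaling we can deform $f$ to $\cos2\theta$ through polynomials with four simple zeros. The coefficient of $z^2$ in Eq. \eqref{eq:f} is $a^2/4$, and it is never zero along this path. So the path lifts to a path of coefficients $(a,p,q)$, and hence of regular nets. At its end $a=\pm\sqrt2$, $p=0$ and $q=-1$.

For this last net put $z'=az-u$ and $u'=-u$. Then
\[
(2h_1+h_3,\,-h_2,\,-h_3)=\bigl(|z'|^2-|e|^2,\ 2\im(u'\overline e),\ |u'|^2-2\re(z'\overline{u'})-|e|^2\bigr).
\]
The recombination on the left has determinant $2$. The net on the right is that of Example \ref{ex:double} with $(a,p,q)=(1,0,1)$. As $a$ decreases from $1$ to $0$ the polynomial $\re(az)^2+1$ stays positive, so this net is joined by regular nets to that of case (i).
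\end{proof}

\subsection{Rotating one circle}
In the unitary coordinates $z$ and $v_\pm=(e\pm u)/\sqrt2$ we have
\[
h^0=\bigl(|z|^2-\tfrac12(|v_+|^2+|v_-|^2),\ 2\im(v_+\overline{v}_-),\ -2\re(v_+\overline{v}_-)\bigr),
\]
and $C_\pm$ lies in the line $v_\mp=0$. Let $g^\pm_\varphi\in\mathrm U(3)$ multiply $v_\pm$ by $\exp(i\varphi)$ and fix the other two coordinates. Then $h^0\circ g^\pm_\varphi=A^\pm_\varphi\circ h^0$, where $A_\varphi^\pm\in\mathrm{SO}(3)$ rotates the last two components through an angle $\varphi$, in one direction or the other.

Let the group $\mathcal G=\mathrm U(3)\times\mathrm{SO}(3)$ act on $\cN$ by $(g,A)h=A\circ h\circ g^{-1}$. The two loops $\varphi\mapsto(g^\pm_\varphi,A^\pm_\varphi)$ in $\mathcal G$ fix $h^0$. The first turns $C_+$ once and fixes $C_-$ pointwise, and the second does the opposite. Both represent $(1,1)$ in $\pi_1(\mathcal G)=\bbZ\times\bbZ_2$.

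\begin{prop}
\label{prop:surgery}
Suppose $\Phi$ satisfies Condition \ref{cond:Phi}. Let $b_1,\dotsc,b_n$ be distinct points at which $\Phi$ is split, with $n$ even. For each $j$ choose one circle of the fibre over $b_j$ and one of the two unit surgeries on it, using a circle of a nearby fibre as longitude. Then the manifold obtained from $Z(\Phi)$ by these surgeries is diffeomorphic to $Z(\Phi')$ for some $\Phi'$ satisfying Condition \ref{cond:Phi}.
\end{prop}

\begin{proof}
Choose disjoint discs $D_j$ about the $b_j$ on which $\Phi$ is regular. Deform $\Phi$ in the interior of $D_j$, first making it constant near $b_j$, and then inserting radially a path of regular nets from $\Phi(b_j)$ to $h^0$. All nets over $D_j$ remain regular during the deformation, so $Z(\Phi)$ changes by a diffeomorphism over $\RP^2$. Hence we may assume that $\Phi=h^0$ on a neighbourhood of a smaller closed disc $D_j'$ about $b_j$. The chosen circle is now $C_+$ or $C_-$.

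Cut the trivial principal $\mathcal G$-bundle over $\RP^2$ along each $\partial D_j'$. Reglue it using the loop which turns the chosen circle, or using the inverse loop. These loops fix $h^0$, so $\Phi$ defines a smooth section of the associated bundle with fibre $\cN$. This section cuts out a 3-manifold transversely in the associated bundle with fibre $\CP^2$.

The new manifold is obtained from $Z(\Phi)$ by removing the solid tori $D_j'\times C_\pm$ and regluing them by $(\varphi,x)\mapsto(\varphi,g_{\varphi}x)$, where $g_\varphi$ is the unitary part of the loop. For the circle that was not chosen this map is the identity. For the chosen circle it sends the meridian to the meridian plus or minus the fibre, and inverting the loop changes the sign. So we obtain the required surgeries.

As $\mathcal G$ is connected, principal $\mathcal G$-bundles over $\RP^2$ are classified by
\[
H^2(\RP^2,\pi_1(\mathcal G))=\pi_1(\mathcal G)/2\pi_1(\mathcal G)=\bbZ_2\times\bbZ_2.
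\]
The class of our bundle is the sum of the gluing loops, which is $n\cdot(1,1)=0$. A smooth trivialisation turns the section into the required map $\Phi'$.
\end{proof}

\section{Decomposition of 3-manifolds}

We now cut an arbitrary 3-manifold into a standard piece and an orientable cobordism. The boundary of the standard piece will be divided into two surfaces $F^0,F^1$ and a pair of annuli $E$ joining them.

\begin{defn}
Let $W_0$ be the disjoint union of a solid torus and two balls. Let $E$ be two disjoint meridional annuli in the boundary of the solid torus. Let each of $F^0,F^1$ consist of one of the two remaining annuli and one of the two spheres.

For $k\geq1$ let $S$ be a closed orientable surface of genus $k$, and $A\subset S$ an annulus about a non-separating curve. Let $W_k$ be the interval bundle over $S$ whose first Stiefel--Whitney class is dual to this curve. It is trivial over $A$ and over the complement of $A$. Let $E$ be the part of $\partial W_k$ over $A$, and let $F^0,F^1$ be the two components of the rest.
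\end{defn}

Each component of $W_0$ has an orientation-reversing diffeomorphism preserving this division of the boundary. So all orientations of $W_0$ are equivalent.

\begin{lem}
\label{lem:W}
Every closed connected $3$-manifold $M$ is a union $W_k\cup Q$ along $\partial W_k=\partial Q$, where $Q$ is connected and orientable. We can take $k=0$ if $M$ is orientable, and $k\geq1$ otherwise.
\end{lem}

\begin{proof}
If $M$ is orientable, embed $W_0$ in a ball in $M$. Otherwise let $S$ be a closed embedded surface dual to $w_1(M)$. Adding tubes does not change its class, so we may assume that $S$ is connected. If $S$ is two-sided then it does not separate, since $w_1(M)\neq0$. In that case we add a tube along an arc which leaves $S$ on one side and returns on the other. So we may assume that $S$ is one-sided.

Since $S$ is dual to $w_1(M)$, its complement is orientable and its normal bundle $\nu$ satisfies $w_1(\nu)=w_1(M)|_S$. It follows that $w_1(S)=0$. The non-zero class $w_1(\nu)$ is dual to a non-separating simple closed curve, so a tubular neighbourhood of $S$ is a copy of $W_k$. Its boundary is connected, and hence so is its complement $Q$.
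\end{proof}

We regard $Q$ as a cobordism from $F^0$ to $F^1$ which is a product along $E$. A \emph{splitting of length $l$} is a handle decomposition of this cobordism with $l$ handles of index 1, followed by $l$ handles of index 2, and no others. The level between the two kinds of handle is the \emph{middle surface}. It is connected, because the connected manifold $Q$ is obtained from a neighbourhood of it by attaching 2-handles on both sides.

\begin{lem}
\label{lem:splitting}
The cobordism $Q$ has splittings of every sufficiently large length. Suppose $Q$ and $Q_0$ are two such connected oriented cobordisms with the same oriented boundary, and with splittings of the same length. Let $F$ be the middle surface of $Q_0$. Then, relative to the boundary, $Q$ is diffeomorphic to the result of cutting $Q_0$ along $F$ and regluing by some $\phi\in\Mod(F)$.
\end{lem}

\begin{proof}
Since $Q$ is connected and $F^0,F^1$ are not empty, we can cancel all handles of index 0 and 3 and order the others by index. There are equally many of index 1 and 2 because $\chi(F^0)=\chi(F^1)$. Adding a cancelling pair increases the length by one.

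The lower half of a splitting is a connected oriented manifold obtained by attaching $l$ handles of index 1 to $F^0\times[0,1]$. The surface $F^0$ has one or two components. If it has two, then some handle joins them, and after sliding the others over it we may assume that every handle does. In either case the orientation now determines the attaching maps up to isotopy. So the lower halves of $Q$ and $Q_0$ are diffeomorphic relative to $F^0$ and the adjacent half of $E$. The same holds for the upper halves. On the middle surface the two diffeomorphisms differ by an element of $\Mod(F)$.
\end{proof}

\section{Construction of the families}

Fix $k\geq0$ and $m>k$ with $m\geq3$. We will build a family $\Phi_0$ whose zero set is $W_k\cup Q_0$, where $Q_0$ has a splitting with middle surface $F_m$. The two sheets of Example \ref{ex:sheets} will be joined by $m$ tubes, and each fibre will meet at most two of the tubes.

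\subsection{The equations}
Put $\theta_j=2\pi j/m$ for $1\leq j\leq m$, and choose $r>0$ with
\[
\frac12<r^2<\frac{1}{1+\cos(\pi/m)}.
\]
The family will depend on smooth functions $\rho_\pm:\RP^2\rightarrow\bbR$ and $\psi_1,\dotsc,\psi_m:\RP^2\rightarrow[0,r]$ which satisfy the following condition.

\begin{cond}
\label{cond:data}
At each point at most two of the $\psi_j$ are non-zero. We have $\rho_+=\rho_-=1$ on a neighbourhood of the support of each $\psi_j$. The number $0$ is a regular value of $\rho_\pm$, and $1/\sqrt2$ is a regular value of each $\psi_j$.
\end{cond}

Define functions on $\RP^2\times S^1$ by
\begin{gather*}
f_j=1-\psi_j^2\bigl(1+\cos(\theta-\theta_j)\bigr),\qquad f=f_1\dotsm f_m,\\
\ell=\sum_{i<j}\psi_i\psi_j\cos\bigl(\theta-\tfrac12(\theta_i+\theta_j)\bigr).
\end{gather*}
Over each point of $\RP^2$ at most two factors of $f$ differ from $1$, and at most one term of $\ell$ is non-zero. The identity
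\[
\cos(\theta-\theta_i)\cos(\theta-\theta_j)=\cos^2\bigl(\theta-\tfrac12(\theta_i+\theta_j)\bigr)-\sin^2\tfrac12(\theta_i-\theta_j)
\]
then shows that $f-\ell^2$ has degree at most 1 as a trigonometric polynomial. Hence there are smooth functions $a,p,q$ on $\RP^2$ such that $\ell=\re(az)$ and Eq. \eqref{eq:f} holds. Put $\alpha=\frac12(\rho_++\rho_-)$ and $\beta=\frac12(\rho_+-\rho_-)$, and let $\Phi$ be the family of nets given by Eq. \eqref{eq:net}.

\begin{lem}
\label{lem:transverse}
If Condition \ref{cond:data} holds, then $\Phi$ satisfies Condition \ref{cond:Phi}.
\end{lem}

\begin{proof}
Away from the supports of the $\psi_j$ we have $a=p=0$ and $q=1$. There Eq. \eqref{eq:affine} becomes $w=\pm1$, $|z|^2=\rho_\pm$, and these equations are transverse because $0$ is a regular value of $\rho_\pm$.

Near the supports the equations are $|z|=1$ and $w^2=f$, so we need $0$ to be a regular value of $f$. By the choice of $r$ the set $\{f_j\leq0\}$ lies in the sector $|\theta-\theta_j|<\pi/m$. These sectors are disjoint, so we may treat each $f_j$ separately. At a zero of $f_j$ we have $\partial f_j/\partial\theta\neq0$ unless $\theta=\theta_j$. In that case $\psi_j=1/\sqrt2$, so $\mathrm d\psi_j\neq0$ and $\mathrm df_j\neq0$.
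\end{proof}

\subsection{Choice of the functions}
Let $R=[-m-3,m+3]\times[0,1]$ be a rectangle in $\RP^2$, with coordinates $(s,t)$. On $R$ we take $\rho_+=1$. We take $\rho_-$ to be an even function of $s$ which equals $1$ for $|s|\leq m+1$, equals $-1$ near $|s|=m+3$, and has simple zeros at $\pm(m+2)$ and no other zeros.

Let $\eta\geq0$ be a smooth even function supported in $[-\frac14,\frac14]$, with $\eta(0)=1$, $\eta''(0)<0$, and $\eta'<0$ on $(0,\frac14)$. On $R$ we put
\[
\psi_j(s,t)=r_j(t)\,\eta\bigl(s-s_j(t)\bigr),
\]
where $r_j$ and $s_j$ are smooth functions chosen as follows.
\begin{itemize}
\item[(i)] For $j>k$ we have $s_j=j$. The function $r_j$ takes values in $[0,r]$, vanishes near $t=0$ and $t=1$, and equals $r$ on $[\frac13,\frac23]$. It takes the value $1/\sqrt2$ exactly twice, with non-zero derivative.
\item[(ii)] For $j\leq k$ we have $r_j=r$, and $s_j=j$ for $t\leq\frac23$. After that the $s_j$ move from $j$ to $-j$, one at a time, and they are constant near $t=1$.
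\end{itemize}
At each time all but at most one of the $s_j$ are at distinct integers. So no three of the $\psi_j$ are non-zero at the same point.

We extend the functions over $\RP^2$ in one of two ways. If $k=0$, we take $R$ inside an affine chart and extend the $\psi_j$ by zero. We extend $\rho_\pm$, with $0$ as a regular value, so that the sets $\{\rho_\pm\geq0\}$ are discs in the chart. The first disc contains $R$ in its interior. The second is the strip $|s|\leq m+2$ of $R$ with a half-disc attached at each end.

If $k\geq1$, we write $\RP^2$ as the union of a disc and the M\"obius band
\[
[-m-3,m+3]\times[0,2]\big/\,(s,2)\sim(-s,0).
\]
We make all the functions independent of $t$ for $1\leq t\leq2$. They are smooth on the band because $\eta$ and $\rho_-$ are even and $s_j(1)=-s_j(0)$ for $j\leq k$. On the disc we put $\rho_\pm=\pm1$ and $\psi_j=0$.

In both cases Condition \ref{cond:data} holds. We write $\Phi_0$ for the resulting family, and $Q_0$ for the part of $Z(\Phi_0)$ over $R$. It is orientable, since it has trivial normal bundle in $R\times\CP^2$. If $k=0$, the same argument over the affine chart orients all of $Z(\Phi_0)$.

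\begin{prop}
\label{prop:model}
We have $Z(\Phi_0)=W_k\cup Q_0$, where $F^0$ and $F^1$ lie over the sides $t=0$ and $t=1$ of $R$. The cobordism $Q_0$ is connected, and $t$ defines a splitting of length $m-k$. Over $\frac13\leq t\leq\frac23$ the family does not depend on $t$, and the levels of $t$ are copies of $F_m$.
\end{prop}

\begin{proof}
Fix $t$. The set $B_j=\{f_j\leq0\}$ in the $(s,\theta)$-cylinder is empty if $r_j<1/\sqrt2$. If $r_j>1/\sqrt2$ it is a smooth disc, which is star-shaped about its \emph{centre} $(s_j,\theta_j)$, and whose boundary is transverse to the rays from the centre. So if no $r_j$ equals $1/\sqrt2$, the level of $t$ is regular and is obtained as follows. We take the upper sheet, which is an annulus, and the lower sheet, which is the sphere $|z|^2=\rho_-(s)$. We remove the interiors of the $B_j$ from both, and glue them along the circles $\partial B_j$, on which $w=0$. For $\frac13\leq t\leq\frac23$ this gives $F_m$.

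The critical points of $t$ are the points where $r_j=1/\sqrt2$, $s=j$, $\theta=\theta_j$ and $w=0$, for $j>k$. Near such a point the equation of $Q_0$ has the form $f_j=gw^2$ with $g>0$. The Hessian of $f_j$ in $(s,\theta)$ is positive definite there, and $\partial f_j/\partial t$ is a negative multiple of $r_j'$. So the critical point is non-degenerate, of index 1 if $r_j'>0$ and of index 2 if $r_j'<0$. This gives the splitting. Since $F_m$ is connected, so is $Q_0$.

Now consider the part of $Z(\Phi_0)$ over the complement of the interior of $R$. If $k=0$, the upper sheet lies over an annulus and its circles shrink to points along the outer boundary. So it is a solid torus whose meridians are the fibres. The lower sheet gives a ball over each half-disc. Together these form $W_0$.

If $k\geq1$, the complement of the interior of $R$ is the union of the strip $1\leq t\leq2$ and the disc. It is a M\"obius band, fibred by intervals which on the strip are the segments with $s$ constant. The family $\Phi_0$ is constant along these intervals. So the zero set is the pull-back of this interval bundle to the surface $S$ lying over the core circle.

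The surface $S$ has trivial normal bundle in $S^1\times\CP^2$, so it is orientable. It consists of a torus from the upper sheet and a sphere from the lower sheet, joined by $k$ tubes, so it is connected of genus $k$. Its part over the disc is a single annulus $A$, and the first Stiefel--Whitney class of the pulled-back bundle is dual to the core of $A$. This core does not separate: it is crossed once by the closed curve $\theta=\pi/m$ in the upper sheet, which misses all the $B_j$. Hence the bundle is $W_k$. The part of its boundary over $A$ lies over the sides $|s|=m+3$ of $R$, as required.
\end{proof}

\subsection{Moving the standard curves into fibres}
We choose the identification of the middle surface with $F_m$ so that $\mu_i=\partial B_i$, the curves $\lambda_i^\pm$ are the two circles over $s=i+\frac12$, and $\delta_i$ is the double of the straight segment between the centres of $B_i$ and $B_{i+1}$. This segment is taken in the sector $\theta_i\leq\theta\leq\theta_{i+1}$, which meets no other $B_j$.

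\begin{lem}
\label{lem:move}
Let $c$ be a standard curve and $J\subset(\frac13,\frac23)$ a closed interval. We can change $\Phi_0$ over the interior of the part $t\in J$ of $R$, keeping Condition \ref{cond:Phi}, so that the following hold.
\begin{itemize}
\item[(i)] The zero set over this part is still identified with $F_m\times J$, by a diffeomorphism which preserves $t$ and is unchanged near the boundary.
\item[(ii)] For some $t_0$ in the interior of $J$, a curve isotopic to $c$ in $F_m\times\{t_0\}$ is one circle of a fibre at which the net is split.
\end{itemize}
\end{lem}

\begin{proof}
All the $\psi_j$ vanish at $s=i+\frac12$. So for $c=\lambda_i^\pm$ no change is needed, by Lemma \ref{lem:split}(i).

For the other curves, let one parameter $s_i$ take any value $\sigma\in[0,i]$, while $s_j=j$ for $j\neq i$ and all $r_j=r$. The discs $B_j$ stay in their own sectors, so we obtain a smooth family of surfaces $F(\sigma)$, constant near the boundary, with $F(i)=F_m$. We trivialise this family. The curves $\mu_i$ and $\delta_{i-1}$, defined as above using the moving centre, vary smoothly with $\sigma$. So their isotopy classes are constant.

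Suppose $c=\mu_i$, and put $\sigma_0=0$. In $F(\sigma_0)$ the part $s\leq\frac12$ of the lower sheet is a disc with only $B_i$ removed. So $\mu_i$ is isotopic to the lower circle over $s=\frac12$, where the net is split by Lemma \ref{lem:split}(i).

Suppose $c=\delta_{i-1}$, and put $\sigma_0=i-1$. In $F(\sigma_0)$ the centres of $B_{i-1}$ and $B_i$ both lie over $s=i-1$, so $\delta_{i-1}$ is one circle of the fibre there. On this fibre each of $f_{i-1}$ and $f_i$ has two simple zeros, and the four zeros are distinct. So the net is split by Lemma \ref{lem:split}(ii).

In either case we replace the constant $s_i$ by a smooth function $\sigma(t)$ with values in $[0,i]$, which equals $i$ near the ends of $J$ and equals $\sigma_0$ at some $t_0$. Condition \ref{cond:data} still holds, since only one $s_i$ moves. Pulling back the trivialisation by $\sigma(t)$ gives (i), and we have just checked (ii).
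\end{proof}

\section{Results and further work}

We can now put the pieces together.

\begin{thm}
\label{thm:main}
Let $M$ be a closed connected $3$-manifold. For every sufficiently large $d$ there is a smooth complete intersection
\[
X\subset\CP^2\times\CP^2\times\CP^2
\]
of three hypersurfaces of degree $(2d,1,1)$, invariant under the involution $\tau$ of Eq. \eqref{eq:tau}, such that $X(\bbR)$ is diffeomorphic to $M$. The threefold $X$ is simply-connected and minimal, with $\kappa(X)=2$, and the first projection $X\rightarrow\CP^2$ is a flat elliptic fibration defined over $\bbR$.
\end{thm}

\begin{proof}
Write $M=W_k\cup Q$ as in Lemma \ref{lem:W}. By Lemma \ref{lem:splitting} we can choose $m>k$, with $m\geq3$, such that $Q$ has a splitting of length $m-k$. For these $k$ and $m$, Proposition \ref{prop:model} gives $Z(\Phi_0)=W_k\cup Q_0$.

We identify the two copies of $W_k$ and arrange that $Q$ and $Q_0$ have the same oriented boundary. If $k=0$ this holds when the identification preserves the orientations coming from $M$ and $Z(\Phi_0)$. If $k\geq1$ the boundary is connected, and we choose the orientation of $Q$ to match. By Lemma \ref{lem:splitting}, $M$ is obtained from $Z(\Phi_0)$ by cutting along $F_m$ and regluing by some $\phi\in\Mod(F_m)$.

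By Proposition \ref{prop:generate}, $\phi$ is a product of twists $T_{c_1}^{\pm1},\dotsc,T_{c_n}^{\pm1}$ about standard curves. The curve $\lambda_0^-$ bounds a disc, so its twist is trivial. Inserting this twist if necessary, we may assume that $n$ is even.

Choose disjoint intervals $J_1,\dotsc,J_n$ in $(\frac13,\frac23)$, in the order in which the twists are applied, and apply Lemma \ref{lem:move} to each pair $c_j$, $J_j$. We obtain a family $\Phi$ whose zero set is identified with $Z(\Phi_0)$. In it a curve isotopic to $c_j$, in a level $t_j\in J_j$, is one circle of a split fibre. The nearby fibres in the same level contain parallel copies of this curve, so the longitudes of Propositions \ref{prop:twistsurgery} and \ref{prop:surgery} agree.

By Proposition \ref{prop:twistsurgery}, $M$ is obtained from $Z(\Phi)$ by unit surgeries on these $n$ circles. By Proposition \ref{prop:surgery}, $M$ is diffeomorphic to $Z(\Phi')$ for some $\Phi'$ satisfying Condition \ref{cond:Phi}. The theorem now follows from Proposition \ref{prop:algebraic}.
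\end{proof}

\begin{cor}
\label{cor:all}
Every closed $3$-manifold, connected or not, is diffeomorphic to the real locus of a smooth real projective minimal elliptic threefold of Kodaira dimension $2$.
\end{cor}

\begin{proof}
Suppose the manifold has $n$ components. Take a real conic bundle surface whose real locus is $n$ spheres, and blow up one point on each. This gives a smooth real surface $Y\subset\CP^N$ whose real locus is $n$ copies of $\RP^2$. The proof of Theorem \ref{thm:main} gives a family of nets over each copy, and these extend to a smooth map $\RP^N\rightarrow\cN$. The proof of parts (i) and (ii) of Proposition \ref{prop:algebraic} now applies in $Y\times\CP^2\times\CP^2$. The canonical bundle of the resulting threefold is the pull-back of $K_Y\otimes\mathcal O_Y(6d)$, which is ample on $Y$ for large $d$.
\end{proof}

In particular the implication in \cite[Question 2.5]{KollarII} fails for every closed hyperbolic 3-manifold. Theorem \ref{thm:main} also shows that any finite collection of closed connected 3-manifolds occurs within a single deformation family of complex threefolds, for a single involution of the ambient space.

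For a closed 3-manifold $M$ one can consider the least Kodaira dimension of a smooth projective threefold with real locus $M$. We have shown that it is always at most 2, whereas Theorem \ref{thm:NT} gives only the trivial bound 3. It is at least 0 when $M$ is hyperbolic, by the theorem of Viterbo and Eliashberg \cite{Kharlamov}. We expect that the value 2 is attained, but we have not proved this. A proof would need restrictions on the real loci of Calabi--Yau threefolds and on real degenerations of surfaces of Kodaira dimension 0.

It would also be interesting to know whether every closed manifold of dimension at least 4 has a model which is not of general type. The approximation argument of Proposition \ref{prop:algebraic} works over a base of any dimension, apart from the claim of flatness. The topological argument does not extend directly. It uses only generators of the mapping class group, and in dimension 4 it seems that one would have to realise the relations as well.

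\end{document}
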